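\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Periodic Orbits near Invariant Sets of Symplectic Maps:\\
Closing Lemmas beyond the $C^1$ Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a localized closing lemma in a H\"older topology $C^{1+\alpha}$ for
$C^2$ symplectic diffeomorphisms in every dimension. If an orbit returns within
distance $\delta$ of its starting point, then a Hamiltonian perturbation of
$C^{1+\alpha}$ size $O(\delta^\alpha)$ creates a periodic orbit contained in the
$\delta^{1/4}$-neighborhood of the orbit segment. There is no assumption on
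hyperbolicity or on the return time. When the return time is at most a small
power of $1/\delta$, the segment itself can be closed, in $C^r$ for any $r<2$.
As a consequence, every compact invariant set of a $C^{1+\alpha}$-generic
symplectic diffeomorphism has periodic orbits in all of its neighborhoods. We
also obtain ergodic closing lemmas with $r>1$ for uniquely ergodic subsystems
and for measures of small dimension.
\end{abstract}

\section{Introduction}

The {\it closing problem} asks whether recurrent motion can be made periodic by
a small change of the dynamics. The answer depends on the topology in which the
change is measured. In the $C^1$ topology it has been understood since the work
of Pugh. Its extension to finer topologies is the tenth problem on Smale's list
\cite{smale}.

For many purposes one must also control the {\it location} of the new orbit. A
periodic orbit which passes once near an invariant torus or Cantor set, and
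spends the rest of its time elsewhere, says little about that set. This paper
concerns the localized problem, in which the entire periodic orbit has to stay
near a given invariant set. Such sets typically have zero volume and may have no
geometric structure.

\bigskip
\noindent {\bf Setting and questions}

\smallskip
Throughout, $(M,\omega)$ is a closed symplectic manifold of dimension $2n$ with
a compatible Riemannian metric, and $f$ is a $C^2$ symplectic diffeomorphism of
$M$. We consider perturbations $h\circ f$ where $h$ is a $C^\infty$ Hamiltonian
diffeomorphism. In particular they are Hamiltonian if $f$ is. For a given
$r>1$, we ask:

{\it
\begin{itemize}
\item[{\bf Q1}] {\bf (Invariant sets)} Given a nonempty compact invariant set,
can a $C^r$-small perturbation create a periodic orbit contained in a prescribed
neighborhood of it?
\item[{\bf Q2}] {\bf (Invariant measures)} Is every ergodic measure a limit of
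measures on periodic orbits of $C^r$-small perturbations?
\item[{\bf Q3}] {\bf (Cost)} Can the size of the perturbation be bounded by a
power of the distance at which an orbit returns?
\end{itemize}}

\noindent We answer {\bf Q1} and {\bf Q3} affirmatively, for all $f$, with
$r=1+\alpha$ and $\alpha>0$ depending only on the dimension. For {\bf Q2} we
give an affirmative answer for two classes of measures.

\bigskip
\noindent {\bf Earlier works}

\smallskip
For $r=1$, {\bf Q1} and {\bf Q2} are settled by Ma\~n\'e's refinement of the
closing lemma of Pugh \cite{pugh} and Pugh--Robinson \cite{pr}.

\begin{theorem} {\rm \cite{mane, arnaud}}
Let $\mu$ be an $f$-invariant probability measure. For $\mu$-a.e.\ $x$ and every
$\eta>0$, there are a symplectic diffeomorphism $g$ which is $\eta$-close to $f$
in the $C^1$ topology and $R\ge1$ such that $g^Rx=x$ and $d(g^jx,f^jx)<\eta$ for
$0\le j\le R$.
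\end{theorem}

The proof spreads a correction over a bounded number of iterates of a tiny box.
The $C^r$ size of such a perturbation, for $r>1$, blows up as the box shrinks.
On surfaces, Floer theory gives a different approach.

\begin{theorem} {\rm \cite{ai, cpz, eh}}
A $C^\infty$-generic area-preserving diffeomorphism of a closed surface has a
dense set of periodic points.
\end{theorem}

These periodic orbits meet a given open set, but are not confined to it. In
higher dimensions, smooth closing lemmas have been proved for some partially
hyperbolic maps \cite{xz, gs}, and for special systems such as ellipsoids and
pseudo-rotations \cite{cdpt, cs}; see the survey \cite{irie}. For autonomous
Hamiltonian flows the $C^\infty$ closing lemma is false \cite{herman}. The work
closest to ours is that of \c{C}ineli, Seyfaddini and Tanny \cite{cst}, who
obtain $C^\infty$ ergodic closing lemmas near invariant Lagrangian submanifolds
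under Floer-theoretic hypotheses. Our topology is weaker than theirs, but the
invariant set is arbitrary. We know of no published answer to {\bf Q1} in this
generality for any $r>1$.

\section{Statement of Results}

Sect.~2.1 contains two quantitative closing lemmas. Their consequences for
invariant sets, invariant measures and generic maps are stated in Sect.~2.2.

\subsection{Closing with polynomial bounds}

A {\it loop} of length $R$ is a sequence $x=(x_j)_{j\in\Z/R\Z}$ of points of
$M$. Its {\it jumps} are the numbers $d(fx_{j-1},x_j)$, and its {\it defect} is
$$
F(x)=\Big(\sum_j d(fx_{j-1},x_j)^2\Big)^{1/2}.
$$
For example, an orbit segment $p,fp,\dots,f^{R-1}p$ is a loop with defect
$d(f^Rp,p)$.

\bigskip
\noindent {\bf Theorem A.} {\it There is $\alpha=\alpha(n)>0$ such that for
every $f$ as above there are $C,\delta_0>0$ with the following property. Let a
loop of any length $R_0$ have defect at most $\delta\le\delta_0$, and let $U$ be
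the $\delta^{1/4}$-neighborhood of its set of points. Then there is a
Hamiltonian diffeomorphism $h$ supported in $U$ such that
\begin{itemize}
\item[(a)] $\|h-\id\|_{C^{1+\alpha}}\le C\delta^\alpha$;
\item[(b)] $h\circ f$ has a periodic orbit of period at most $R_0$ contained in
$U$.
\end{itemize}}

For short loops, both the topology and the conclusion can be improved.

\bigskip
\noindent {\bf Theorem B.} {\it Let $1<r<2$ and $\ve=\ve(r)=\frac{2-r}{160r}$.
For every $f$ as above there is $\delta_0>0$ with the following property. Let
$x$ be a loop of length $R\le\delta^{-\ve}$ whose jumps are all at most
$\delta\le\delta_0$. Then there are a loop $z$ of length $R$ and a Hamiltonian
diffeomorphism $h$, supported in the $\delta^{1/2}$-neighborhood of $\{x_j\}$,
such that
$$
\|h-\id\|_{C^r}\le\delta^\ve,\qquad h(fz_{j-1})=z_j,\qquad
d(z_j,x_j)\le\delta^{1/2}\quad\mbox{for all } j .
$$}

\noindent {\it Remark.} Theorem B has the form of Anosov's closing lemma, with a
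perturbation taking the place of hyperbolicity. The points of $x$ are not
assumed to be separated from one another.

\subsection{Invariant sets, invariant measures and generic maps}

Below, $\alpha$ is as in Theorem A.

\bigskip
\noindent {\bf Theorem C.} {\it Let $\Lambda$ be a nonempty compact
$f$-invariant set. There are Hamiltonian diffeomorphisms $h_k\to\id$ in
$C^{1+\alpha}$ and periodic orbits $O_k$ of $h_k\circ f$ with
$\max_{z\in O_k}d(z,\Lambda)\to0$. Moreover:
\begin{itemize}
\item[(a)] if $\Lambda$ is minimal, then $O_k\to\Lambda$ in the Hausdorff metric;
\item[(b)] if $f|_\Lambda$ is uniquely ergodic, then the uniform measures on
$O_k$ converge to its invariant measure.
\end{itemize}}

\noindent {\bf Theorem D.} {\it Let $1<r<2$, and let $\mu$ be an invariant
probability measure carried by a Borel set of Hausdorff dimension less than
$\ve(r)$. Then for $\mu$-a.e.\ $p$ and every $\eta>0$, there are a Hamiltonian
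diffeomorphism $h$ with $\|h-\id\|_{C^r}<\eta$, a point $z$ and an integer
$R>1/\eta$ such that $g=h\circ f$ satisfies
$$
g^Rz=z\qquad\mbox{and}\qquad d(g^jz,f^jp)<\eta\quad\mbox{for } 0\le j<R .
$$}

Let $\mathcal S$ be the closure of the set of $C^2$ symplectic diffeomorphisms
in $\mathrm{Diff}^{1+\alpha}(M)$. It is a Baire space.

\bigskip
\noindent {\bf Theorem E.} {\it For every $g$ in a residual subset of
$\mathcal S$, each neighborhood of each nonempty compact $g$-invariant set
contains an entire periodic orbit of $g$. In particular, every minimal set of
$g$ is a Hausdorff limit of periodic orbits of $g$, and every nonempty locally
maximal compact invariant set contains a periodic orbit.}

\bigskip
\noindent {\bf Remarks on what is not proved.} The orbit in Theorem A stays near
the given loop, but it may visit only part of it. For this reason we do not
obtain {\bf Q2} for all ergodic measures, nor do we close an arbitrary recurrent
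orbit through its starting point. Our $\alpha$ is small, of order $n^{-4}$, and
the methods do not reach $r=2$.

\section{Ideas Common to the Proofs}

Each jump of a loop can be removed by a small bump, provided the point at which
it occurs is far enough from all other points of the loop. In $C^r$, a jump of
size $t$ needs a free ball of radius much larger than $t^{1/r}$. The difficulty
is to make this room.

The symplectic form helps because it makes the linearized closing equation
self-adjoint. Obstructions to solving the equation are then also approximate
solutions of the homogeneous equation. In other words, {\it where a jump cannot
be removed by shadowing, the loop can slide almost freely}. We use these slides
to separate its points.

Several ingredients are borrowed. Spreading a correction over many iterates is
Pugh's idea \cite{pugh}. Splitting a loop at a close return is used there and in
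ergodic optimization \cite{contreras}. The penalized minimization in Sect.~5.1
is in the spirit of Ekeland \cite{ekeland}. The choice of $\tau$ in Sect.~4.2 is
an elementary form of spectral averaging \cite{wegner}, and Lemma~\ref{discs}
uses Weyl solutions at complex energy, as in \cite{ks}.

\bigskip
\noindent {\bf I. Conventions and charts.} The letter $C$ denotes constants
depending only on $M$, $f$ and $r$, and $\delta$ is always as small as needed in
terms of these. For a sequence of vectors, $\|\cdot\|$ is the $\ell^2$ norm.

Write $\omega(u,v)=\langle Ju,v\rangle$ with $J$ orthogonal and $J^2=-1$. A
symplectic linear map $A$ between tangent spaces satisfies $A^*JA=J$ and
$AJA^*=J$. Composing the charts of a finite Darboux atlas with affine symplectic
maps gives, for each $p\in M$, a symplectic chart $\Psi_p$ defined on a ball of
fixed radius in $T_pM$, with $\Psi_p(0)=p$ and $D\Psi_p(0)=\id$. These charts
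and their inverses have derivatives bounded uniformly in $p$. In particular,
\begin{equation}\label{metric}
d(\Psi_p\xi,\Psi_p\zeta)=\big(1+O(|\xi|+|\zeta|)\big)\,|\xi-\zeta| .
\end{equation}

\medskip
\noindent {\bf II. Bumps.}

\begin{lemma}\label{bump}
Let $1<r<2$ and $a,s\in(0,1]$. Let $H$ be a smooth function supported near the
center of a chart, with $|D^kH|\le as^{2-k}$ for $k=1,2,3$. Then its time-one
map satisfies $\|h-\id\|_{C^r}\le Cas^{1-r}$. For a sum of such functions with
disjoint supports, the same holds with the largest of the individual bounds.
\end{lemma}

\begin{proof}
After dilating the chart by $1/s$, the vector field has $C^2$ norm at most $Ca$.
Hence $|h-\id|\le Cas$, $|Dh-\id|\le Ca$ and $|D^2h|\le Ca/s$, and the bound
follows by interpolation. For the last assertion, note that at most two of the
summands contribute to a given H\"older quotient.
\end{proof}

Cutting off a linear Hamiltonian, we see that a point at distance $t\ll s$ from
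$p$ can be sent to $p$ by a Hamiltonian diffeomorphism supported in $B(p,s)$,
at a $C^r$ cost of
\begin{equation}\label{push}
Ct\,s^{-r}.
\end{equation}

\medskip
\noindent {\bf Proof of Theorems C--E assuming Theorems A and B.}
For Theorem C, apply Theorem A to closer and closer returns of a recurrent point
of $\Lambda$. Every Hausdorff limit of the resulting orbits is a nonempty
compact $f$-invariant subset of $\Lambda$. Every limit of their uniform measures
is an $f$-invariant measure on $\Lambda$. This gives (a) and (b).

For Theorem D we use Boshernitzan's theorem \cite{bosh}: if $T$ preserves a
probability measure on a separable metric space of zero $s$-dimensional
Hausdorff measure, then $\liminf_{R}R^{1/s}d(T^Rp,p)=0$ almost everywhere. We
apply it with $s=\ve(r)$ to the union of the iterates of the given Borel set.
For a.e.\ $p$ there are infinitely many $R$ with $d(f^Rp,p)\le R^{-1/\ve}$, and
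Theorem B applies with $\delta=R^{-1/\ve}$.

For Theorem E, let $V,W$ be finite unions of sets from a countable basis, with
$\overline V\subset W$. Consider the set of $g\in\mathcal S$ which either have
no full orbit in $\overline V$ or have a nondegenerate periodic orbit contained
in $W$. This set is open. It is dense by Theorem C, since a periodic orbit can
be made nondegenerate by a smooth small Hamiltonian perturbation of the
derivative at one of its points. Now intersect over all pairs $V,W$.
\hfill$\square$

\section{Short Loops: Proof of Theorem B}

We will compose $f$ with rotations through a small angle about suitably chosen
centers. Points of the loop which cannot be separated will be given a common
center. We begin with the linear algebra which makes this possible.

\subsection{A grouping lemma}

\begin{lemma}\label{group}
Let $B$ be large in terms of $n$, let $R\le B$, and let $V=(\R^{2n})^R$. Let $G$
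be a symmetric operator on $V$, $x\in V$ and $s>0$. Then there are a partition
of the $R$ indices and a vector $c\in V$, constant on its blocks, such that
$\|c-x\|\le B^{10}s$ and $m=x+G(c-x)$ satisfies
$$
|m_i-m_j|\ge s\qquad\mbox{whenever $i$ and $j$ lie in different blocks.}
$$
\end{lemma}

\begin{proof}
Put $\eta=B^{-5}$, $\Delta=B^8s$ and $\pi_{ij}v=v_i-v_j$. Start from the
partition into singletons. Let $P_k$ be the orthogonal projection onto the
vectors that are constant on blocks after $k$ steps, so $P_0=1$. At step $k$, if
there are $i,j$ in different blocks with
\begin{equation}\label{merge}
|x_i-x_j|\le\Delta\qquad\mbox{and}\qquad\|\pi_{ij}GP_{k-1}\|\le\eta,
\end{equation}
we merge their blocks and write $\pi_k=\pi_{ij}$. The process stops after $q<R$
steps. Let $P=P_q$.

We claim that
\begin{equation}\label{small}
\|G(1-P)\|\le R^{5/2}\eta .
\end{equation}
The selected pairs are the edges of a forest. Thus every $v\in\ker P_k$ can be
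written as $\sum_{l\le k}\pi_l^*v^l$ with $|v^l|\le\sqrt R\,\|v\|$; up to sign,
$v^l$ is the sum of the entries of $v$ on one side of the $l$th edge. For
$l\le k$ we have $P_{k-1}=P_{k-1}P_{l-1}$, and $\|P_{l-1}G\pi_l^*\|\le\eta$ by
(\ref{merge}) and the symmetry of $G$. Therefore
$$
\|P_{k-1}G(1-P_k)\|\le R^{3/2}\eta .
$$
Let $Q_k=P_{k-1}-P_k$ for $k\le q$, and $Q_{q+1}=P$. These are mutually
orthogonal projections with sum $1$. The last inequality gives
$\|Q_lGQ_k\|\le R^{3/2}\eta$ when $k\le q$ and $l\ge k$. By symmetry of $G$ the
same holds when $l<k\le q$. So $G(1-P)$ has at most $R\times R$ blocks, each of
norm at most $R^{3/2}\eta$, and (\ref{small}) follows.

Let $w=(1-P)x$. The points $x_i$ of a block have diameter at most $R\Delta$, so
$\|w\|\le R^{3/2}\Delta$, and $\|Gw\|\le\Delta/B$ by (\ref{small}). Take
$c=Px+\zeta$, where $\zeta$ is uniformly distributed in the ball of radius
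$\Delta$ in the range of $P$. Then $\|c-x\|\le B^{10}s$ and $m=x-Gw+G\zeta$.

Let $i,j$ lie in different blocks. If $\|\pi_{ij}GP\|\le\eta$, then
$|x_i-x_j|>\Delta$ because the process has stopped. Hence
$|m_i-m_j|\ge\Delta-2\Delta/B-\eta\Delta\ge s$. Otherwise, since the
one-dimensional marginals of $\zeta$ have density at most $C\sqrt R/\Delta$, the
probability that $|m_i-m_j|<s$ is at most $C\sqrt R\,s/(\eta\Delta)\le
CB^{-5/2}$. There are fewer than $B^2$ pairs, so some $\zeta$ works for all of
them.
\end{proof}

\subsection{Solving the closing equation}

Set
$$
\kappa=\frac{2-r}{4r}<\frac14,\qquad B=\delta^{-\ve}=\delta^{-\kappa/40},
\qquad\tau_0=\delta^{1/2-\kappa}.
$$

\medskip
\noindent {\it 1. Coordinates.} Join two points of the loop if their distance is
at most $\delta^{1/4}$. The resulting clusters have diameter at most
$B\delta^{1/4}$. For each cluster use a single chart $\Psi_p$ centered at one of
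its points, and identify $T_pM$ unitarily with $\R^{2n}$. Translate the
coordinates so that different clusters are at distance at least $1$ in
$\R^{2n}$. The loop is now a vector $x\in V$.

For $\xi\in V$, let $z_j=x_j+\xi_j$, and let $w_j$ be the coordinates of
$fz_{j-1}$. Then
$$
w=x+\A\xi+E(\xi),\qquad(\A\xi)_j=A_j\xi_{j-1},
$$
where the $A_j$ are bounded symplectic matrices and
$\|E(0)\|\le2\sqrt B\,\delta$. On a small ball of radius $t$, $E$ has Lipschitz
constant at most $Ct$. Given $\tau>0$ and centers $c\in V$, we want to solve
\begin{equation}\label{rot}
z-w=\tau J(m-c),\qquad m=\tfrac12(z+w).
\end{equation}
This says that $z_j-c_j=e^{\theta J}(w_j-c_j)$, with $\theta=2\arctan(\tau/2)$.
Put $X=\frac12(1+\A)$, $Y=J^{-1}(1-\A)$ and $T=Y-\tau X$. Then (\ref{rot}) is
equivalent to
\begin{equation}\label{fp}
T\xi=-\tau(c-x)+(J^{-1}+\tfrac\tau2)E(\xi).
\end{equation}

\medskip
\noindent {\it 2. The choice of $\tau$.} Since $\A$ preserves the sum of the
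symplectic forms,
$$
\langle Y\xi,X\zeta\rangle=-\tfrac12\big(\omega(\xi,\A\zeta)+\omega(\zeta,\A\xi)\big)
$$
is symmetric in $\xi$ and $\zeta$. Also $\xi=X\xi+\frac12JY\xi$. Hence
$\{(X\xi,Y\xi):\xi\in V\}$ is a Lagrangian subspace of $V\times V$, that is, a
self-adjoint linear relation. By the spectral theorem it is spanned by vectors
$(\cos\beta_k\,v_k,\ \sin\beta_k\,v_k)$, where $(v_k)$ is an orthonormal basis
of $V$.

For each $k$, the set of $\tau\in[\tau_0,2\tau_0]$ with
$|\sin\beta_k-\tau\cos\beta_k|<\tau_0/(16nR)$ has length at most
$\tau_0/(4nR)$. We fix $\tau\in[\tau_0,2\tau_0]$ outside these $2nR$ sets. Then
$T$ is invertible, the operator $G=-\tau XT^{-1}$ is diagonal in the basis
$(v_k)$, and
$$
\|T^{-1}\|\le B^2/\tau,\qquad G^*=G,\qquad\|G\|\le B^2 .
$$

\medskip
\noindent {\it 3. The solution.} Apply Lemma~\ref{group} with
$s=B^4\delta/\tau$. Since $B^{10}s\ll1$, each block lies in one cluster. On the
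ball $\|\xi\|\le2B^{12}s$ we have
$$
\|E(\xi)\|\le2\sqrt B\,\delta+CB^{32}\delta^{1+2\kappa}\le3\sqrt B\,\delta,
\qquad\|T^{-1}\|\,\mathrm{Lip}(E)\le CB^{18}\delta^{2\kappa}\ll1 .
$$
By the contraction principle, (\ref{fp}) has a solution in this ball, and
$$
\xi=-\tau T^{-1}(c-x)+O(s/B),\qquad m=x+G(c-x)+O(s/B).
$$
Consequently $|m_i-m_j|\ge s/2$ for $i,j$ in different blocks, and
$|m_j-c_j|\le2B^{12}s$ for all $j$. Note also that $B^{12}s\ll\delta^{1/2}$.

\medskip
\noindent {\it 4. The perturbation.} For each block choose a cutoff $\chi$ equal
to $1$ on the $s/10$-neighborhood of its points $m_j$, supported in their
$s/5$-neighborhood, with $|D^k\chi|\le Cs^{-k}$ for $k\le3$. The supports
belonging to different blocks are disjoint in $M$. Multiply $\chi$ by the
quadratic Hamiltonian, vanishing at the center $c_j$ of the block, which
generates rotation through $\theta$ about that center. Let $h$ be the time-one
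map of the sum of these functions.

The circular arc from $w_j$ to $z_j$ has length at most $C\tau B^{12}s\ll s$. It
therefore stays where $\chi=1$, and $h(w_j)=z_j$. Lemma~\ref{bump} applies with
$a=C\tau B^{24}\ll1$. As $s\ge\frac12\delta^{1/2+\kappa}$, it gives
$$
\|h-\id\|_{C^r}\le CB^{24}\,\tau s^{1-r}\le CB^{24}\delta^{1-r/2-r\kappa}
=CB^{24}\delta^{r\kappa}\le\delta^\ve .
$$
This proves Theorem B. \hfill$\square$

\section{Arbitrary Loops: Proof of Theorem A}

We first replace the given loop by one of nearly minimal defect $F$. Its points
are automatically about $F$ apart, so all but a few of its jumps can be removed
by bumps. In Sects.~5.2 and 5.3 we clear a larger space around the remaining
jumps.

\subsection{A minimizing loop}

Let $\Gamma$ be the set of points of the given loop. By compactness, there is a
loop $x$ which minimizes
$$
F(x)^{1/2}+\max_j d(x_j,\Gamma)
$$
among loops of length at most $R_0$. Let $R$ be its length and $F=F(x)$. Then
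$F\le\delta$, and $x$ lies within $\delta^{1/2}$ of $\Gamma$. If $F=0$ we take
$h=\id$, so assume $F>0$. If a loop $z$ of length at most $R$ lies within $t$ of
the set $\{x_j\}$, minimality gives
\begin{equation}\label{min}
F(z)^{1/2}\ge F^{1/2}-t .\qquad\mbox{In particular, $F(z)\ge0.95F$ if
$t\le F^{2/3}$.}
\end{equation}

We call the indices $j\in\Z/R\Z$ {\it sites}. The {\it time distance} between
sites is their distance in $\Z/R\Z$.

\bigskip
\noindent {\it 1. Parameters.} Let $\ve=\ve(3/2)$ and
$$
a=2n+6,\quad b=(2n+1)a+4,\quad c=2n^2b+a+4,\quad
\alpha=\frac{\ve}{100(b+c+4)} .
$$
Put
$$
K=F^{-2\alpha},\quad\rho=K^aF,\quad S=K^b,\quad L=K^cF,\quad L'=K^3L,\quad
N=\lceil K^{2(b+c+4)}\rceil .
$$
Then $K$ is large, $N\le2F^{-\ve/25}$, and $SL'\le\sqrt N\,F/K$.

\bigskip
\noindent {\it 2. Short returns.} Suppose that $d(x_j,x_{j+m})\le F^{2/3}$ for
some $j$ and some $1\le m\le10N$. We may take $m\le R$, since $x_{j+R}=x_j$.
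Then $x_j,\dots,x_{j+m-1}$ is a loop with jumps at most $2F^{2/3}$ and length at
most $(2F^{2/3})^{-\ve}$. Theorem B with $r=3/2$ gives all the conclusions of
Theorem A. We therefore assume from now on that
\begin{equation}\label{noshort}
d(x_j,x_{j+m})>F^{2/3}\qquad\mbox{for all $j$ and all }1\le m\le10N .
\end{equation}
In particular, $R>10N$.

\bigskip
\noindent {\it 3. Variations.} Write
$$
\Psi_{x_j}^{-1}\circ f\circ\Psi_{x_{j-1}}(v)=-e_j+A_jv+O(|v|^2).
$$
The $A_j$ are symplectic and bounded together with their inverses, and
$\|e\|=F+O(F^2)$. For a sequence $\xi_j\in T_{x_j}M$, let $x[\xi]$ be the loop
$(\Psi_{x_j}\xi_j)$, and let
$$
(D\xi)_j=\xi_j-A_j\xi_{j-1}.
$$
By (\ref{metric}), the $j$th jump of $x[\xi]$ is
\begin{equation}\label{jump}
\big(1+O(F+\|\xi\|)\big)\,\big|e_j+(D\xi)_j+O(|\xi_{j-1}|^2)\big| .
\end{equation}
We say $\xi$ is {\it admissible} if $\|\xi\|\le F^{3/4}$ and $\|D\xi\|\le F/20$.

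\begin{lemma}\label{sep}
If $\xi$ is admissible and $z=x[\xi]$, then $d(z_i,z_k)>F/10$ for all $i\ne k$.
\end{lemma}

\begin{proof}
By (\ref{jump}), $F(z)\le1.06F$. The sites $i,k$ cut $\Z/R\Z$ into two arcs.
Label them so that the jumps indexed by $i<l\le k$ contribute at most half of
$F(z)^2$. If $d(z_i,z_k)\le F/10$, the loop $z_i,\dots,z_{k-1}$ has defect at
most $1.06F/\sqrt2+F/10<0.95F$. This contradicts (\ref{min}).
\end{proof}

\begin{lemma}\label{kernel}
The sequence $u=Je/F$ satisfies $\|u\|\le2$ and $\|Du\|\le CF^{1/2}$.
\end{lemma}

\begin{proof}
Let $\|\xi\|=1$ and $t=F^{3/2}$. By (\ref{min}), $F(x[t\xi])\ge F-4F^2$. With
(\ref{jump}), this gives $\|e+tD\xi\|\ge\|e\|-CF^2$. Squaring, we get
$\langle D^*e,\xi\rangle\ge-CF^{3/2}$. As $\xi$ is arbitrary,
$\|D^*e\|\le CF^{3/2}$. Finally, $J=A_jJA_j^*$ gives
$$
F\,(Du)_j=A_jJ\,(A_j^*e_j-e_{j-1})=-A_jJ\,(D^*e)_{j-1}. \qedhere
$$
\end{proof}

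Call a site $j$ {\it heavy} if $|e_j|>F/K$, and {\it light} otherwise. There are
at most $2K^2$ heavy sites. For heavy $j$, define a variation $\sigma^j$ by
$\sigma^j_l=(1-|l-j|/N)_+\,u_l$, where $|l-j|$ is the time distance. By
Lemma~\ref{kernel},
\begin{equation}\label{heavy}
|\sigma^j_j|>1/K,\qquad\|\sigma^j\|\le2,\qquad\|D\sigma^j\|\le C/N .
\end{equation}
Thus heavy sites can be moved at very little cost.

\subsection{Loose sites and rigid sites}

We next determine which of the other sites can be moved.

\begin{lemma}\label{discs}
For each site $i$ there are $n$-dimensional subspaces
$\Lambda_i^\pm\subset T_{x_i}M$ with the following property. For each
$v\in\Lambda_i^+$ there is a sequence $(\xi_j)_{i\le j\le i+N}$ with $\xi_i=v$,
$\xi_{i+N}=0$ and
$$
\sum_{i<j\le i+N}|\xi_j-A_j\xi_{j-1}|^2\le\frac CN|v|^2,\qquad
\sum_j|\xi_j|^2\le CN|v|^2 .
$$
For each $v\in\Lambda_i^-$ there is a sequence $(\xi_j)_{i-N\le j\le i}$ with
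$\xi_i=v$, $\xi_{i-N}=0$ and the corresponding bounds.
\end{lemma}

\begin{proof}
Take $i=0$ and complexify the tangent spaces. The operator $I=\sqrt{-1}\,J$ is a
self-adjoint involution, and both its eigenspaces have dimension $n$. The
Hermitian form $q(\zeta)=\langle I\zeta,\zeta\rangle$ is preserved by the $A_j$.
For $\Theta=\exp(-I/N)$, splitting $\zeta$ into eigenvectors of $I$ shows that
$$
q(\Theta\zeta)\le q(\zeta)-|\zeta|^2/N .
$$
Consider the solutions of $\zeta_j=\Theta A_j\zeta_{j-1}$ for which
$I\zeta_N=\zeta_N$. Their initial values $\zeta_0$ form a space $W$ of complex
dimension $n$. Since $q(\zeta_N)\ge0$,
\begin{equation}\label{weyl}
\sum_{j=1}^N|A_j\zeta_{j-1}|^2\le Nq(\zeta_0)\le N|\zeta_0|^2 .
\end{equation}

The real quadratic form $|\mathrm{Re}\,\zeta|^2-|\mathrm{Im}\,\zeta|^2$ on $W$
changes sign under multiplication by $\sqrt{-1}$. It is therefore nonnegative on
a real subspace $W'$ of dimension $n$. On $W'$ we have
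$|\zeta|^2\le2|\mathrm{Re}\,\zeta|^2$, so $\Lambda_0^+=\mathrm{Re}\,W'$ has
dimension $n$. For $v=\mathrm{Re}\,\zeta_0$ with $\zeta_0\in W'$, put
$\xi_j=(1-j/N)\,\mathrm{Re}\,\zeta_j$. Since $\|\Theta-1\|\le C/N$,
$$
|\xi_j|\le C|A_j\zeta_{j-1}|,\qquad
|\xi_j-A_j\xi_{j-1}|\le\frac CN|A_j\zeta_{j-1}|\qquad(1\le j\le N).
$$
The required bounds follow from (\ref{weyl}). For $\Lambda_0^-$, apply the same
argument to the matrices $A_j^{-1}$ in reverse order.
\end{proof}

Call a site $i$ {\it rigid} if
$$
|v-w|\ge(|v|+|w|)/S\qquad\mbox{for all }v\in\Lambda_i^-,\ w\in\Lambda_i^+,
$$
and {\it loose} otherwise. At a loose site, choose $v,w$ violating this
inequality and scale them so that $|w|=1$. Then $|v|\le3$. Join the sequence of
Lemma~\ref{discs} for $v$, at times before $i$, to the one for $w$, at times
from $i$ on. Since $\sqrt N\ge S$, this gives a variation $\eta^i$, supported
within time distance $N$ of $i$, with
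\begin{equation}\label{loose}
|\eta^i_i|=1,\qquad\|\eta^i\|\le C\sqrt N,\qquad\|D\eta^i\|\le C/S .
\end{equation}

We will not try to move the rigid sites. The next lemma shows that there are few
of them in any small region.

\begin{lemma}\label{rigid}
For each $j$, at most $CS^{2n^2}$ rigid sites $i$ satisfy $d(x_i,x_j)\le L'$.
\end{lemma}

\begin{proof}
For such a site, write
$\Psi_{x_j}^{-1}\Psi_{x_i}(v)=p_i+T_iv+O(|v|^2)$. Here $|p_i|\le2L'$, and $T_i$
is an isometry up to a factor $1+O(L')$. The pairs
$(T_i\Lambda_i^-,T_i\Lambda_i^+)$ lie in a product of two Grassmannians, of
total dimension $2n^2$. If the lemma fails for a large enough $C$, two of these
sites $i\ne k$ have pairs within angle $1/(100S)$ of each other. Label them so
that the jumps indexed by $i<l\le k$ contribute at most half of $F^2$.

The $n$-dimensional spaces $T_k\Lambda_k^-$ and $T_i\Lambda_i^+$ make an angle
at least $1/(CS)$. So there are $v^-\in\Lambda_k^-$ and $v^+\in\Lambda_i^+$ with
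$$
p_k+T_kv^-=p_i+T_iv^+,\qquad|v^\pm|\le CSL'\le C\sqrt N\,F/K .
$$
By (\ref{noshort}), the time distance between $i$ and $k$ exceeds $10N$. Define
$\xi_l$ for $i\le l\le k$ by using the sequence of Lemma~\ref{discs} for $v^+$
after $i$, the one for $v^-$ before $k$, and zero in between. On this arc,
$\|\xi\|\le CNF$ and $\|D\xi\|\le CF/K$.

Let $z_l=\Psi_{x_l}\xi_l$. Then $d(z_i,z_k)\le C(SL')^2=o(F)$. By (\ref{jump}),
the loop $z_i,\dots,z_{k-1}$ has defect at most $F/\sqrt2+o(F)$. This
contradicts (\ref{min}).
\end{proof}

\subsection{Completing the proof}

We first slide the heavy sites away from everything that we are unable to move.
We then slide their remaining neighbors away from them. We will repeatedly use
the following consequence of (\ref{noshort}): a ball of radius $\frac12F^{2/3}$
contains $x_l$ for at most one site $l$ in any time interval of length $2N+1$.

\bigskip
\noindent {\it 1. Moving the heavy sites.} Call a site {\it exceptional} if it
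is rigid or lies within time distance $N$ of a heavy site. For each $j$, at most
$CS^{2n^2}+2K^2\le C'S^{2n^2}$ exceptional sites $i$ have $d(x_i,x_j)\le L'$.

Let $\sigma=\sum t_j\sigma^j$, where $j$ runs over the heavy sites and the $t_j$
are independent and uniform in $[0,L]$. By (\ref{heavy}),
$$
\|\sigma\|\le4K^2L\ll L',\qquad\|D\sigma\|\le CK^2L/N\le F/K .
$$
Put $y=x[\sigma]$. Let $j$ be heavy and $i\ne j$. If $d(x_i,x_j)>L'$, then
$d(y_i,y_j)>\rho$. Otherwise $i$ and $j$ are at time distance more than $10N$.
Varying $t_j$ then leaves $y_i$ fixed, and moves $y_j$ along a line in its chart
with speed at least $1/K$. So $d(y_i,y_j)\le\rho$ has probability at most
$CK\rho/L$. The sum of these probabilities over heavy $j$ and exceptional $i$ is
at most
$$
CK^2\cdot S^{2n^2}\cdot K\rho/L=C/K<1 .
$$
We may therefore fix $\sigma$ so that
\begin{equation}\label{step1}
d(y_i,y_j)>\rho\qquad\mbox{for all heavy $j$ and all exceptional }i\ne j .
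\end{equation}

\medskip
\noindent {\it 2. Moving their neighbors.} Let $\Ob$ be the set of sites $i$
such that $d(y_i,y_j)\le\rho$ for some heavy $j\ne i$. By (\ref{step1}), each
$i\in\Ob$ is loose and is at time distance more than $N$ from all heavy sites.
By Lemma~\ref{sep}, $\#\Ob\le CK^2(\rho/F)^{2n}$. Moreover, a time interval of
length $2N+1$ contains at most $2K^2$ sites of $\Ob$, since it contains at most
one for each heavy site.

Let $\eta=\sum_{i\in\Ob}t_i\eta^i$, with new parameters $t_i$ that are
independent and uniform in $[0,\rho]$. By (\ref{loose}) and the choice of $b$,
$$
\|D\eta\|\le C\rho\,\#\Ob/S\le F/K,\qquad\|\eta\|\le C\rho\sqrt N\,\#\Ob\le NF .
$$
Thus $\sigma+\eta$ is admissible for all values of the parameters. Put
$z=x[\sigma+\eta]$, and note that $z_j=y_j$ for heavy $j$.

Fix a heavy site $j$. Say that $k\ne j$ {\it threatens} $j$ if
$d(z_k,z_j)\le KF$ for some value of the parameters. If two sites threaten $j$,
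their original positions are within $F^{2/3}$ of each other, so their time
distance exceeds $10N$. Their positions in $z$ therefore depend on disjoint sets
of parameters. It follows that a single choice of the parameters puts {\it all}
the threatening sites within $KF$ of $z_j$. By Lemma~\ref{sep}, there are at
most $CK^{2n}$ of them.

Let $k$ threaten $j$. We claim that $|\eta^i_k|\ge1/(8K^2)$ for some $i\in\Ob$.
If $k\in\Ob$, take $i=k$. If $k\notin\Ob$, then $d(y_k,y_j)>\rho$, so $z_k$ is
able to move a distance at least $\rho/2$. This forces
$\sum_{i\in\Ob}|\eta^i_k|\ge1/4$, and the sum has at most $2K^2$ nonzero terms.
This proves the claim.

Conditioning on all parameters except this $t_i$, we see that
$d(z_k,z_j)\le KF$ has probability at most $CK^2\cdot KF/\rho$. The sum over
heavy $j$ and threatening $k$ is at most
$$
CK^2\cdot K^{2n}\cdot K^{3-a}=C/K<1 .
$$
We may therefore fix $\eta$ so that
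\begin{equation}\label{step2}
d(z_k,z_j)>KF\qquad\mbox{for all heavy $j$ and all }k\ne j .
\end{equation}

\medskip
\noindent {\it 3. The perturbation.} By (\ref{jump}), the jumps of $z$ are at
most $CF/K$ at light sites and at most $3F$ at heavy sites. Take the ball of
radius $F/30$ about $z_l$ for each light site $l$, and the ball of radius $KF/3$
for each heavy site. These balls are pairwise disjoint, by Lemma~\ref{sep} and
(\ref{step2}). In the $l$th ball use a bump which sends $fz_{l-1}$ to $z_l$, and
let $h$ be the composition of the bumps. Then $z$ is a periodic orbit of
$h\circ f$ of period $R\le R_0$. By (\ref{push}) and Lemma~\ref{bump},
$$
\|h-\id\|_{C^{1+\alpha}}\le C\max\Big\{\frac{F/K}{F^{1+\alpha}},\
\frac{F}{(KF)^{1+\alpha}}\Big\}\le\frac{C}{KF^\alpha}=CF^\alpha\le C\delta^\alpha .
$$
The orbit and the support of $h$ lie within
$\delta^{1/2}+CF^{3/4}<\delta^{1/4}$ of $\Gamma$. This proves Theorem~A.
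\hfill$\square$

\small
\begin{thebibliography}{99999}

\bibitem[A]{arnaud} M.-C. Arnaud, \emph{Le ``closing lemma'' en topologie
$C^1$}, M\'em. Soc. Math. Fr. {\bf 74} (1998).

\bibitem[AI]{ai} M. Asaoka and K. Irie, \emph{A $C^\infty$ closing lemma for
Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal. {\bf 26}
(2016), 1245--1254.

\bibitem[B]{bosh} M. Boshernitzan, \emph{Quantitative recurrence results},
Invent. Math. {\bf 113} (1993), 617--631.

\bibitem[CDPT]{cdpt} J. Chaidez, I. Datta, R. Prasad and S. Tanny,
\emph{Contact homology and higher dimensional closing lemmas}, J. Mod. Dyn.
{\bf 20} (2024).

\bibitem[CS]{cs} E. \c{C}ineli and S. Seyfaddini, \emph{The strong closing lemma
and Hamiltonian pseudo-rotations}, J. Mod. Dyn. {\bf 20} (2024).

\bibitem[CST]{cst} E. \c{C}ineli, S. Seyfaddini and S. Tanny, \emph{Ergodic
closing lemmas and invariant Lagrangians}, arXiv:2502.11566.

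\bibitem[C]{contreras} G. Contreras, \emph{Ground states are generically a
periodic orbit}, Invent. Math. {\bf 205} (2016), 383--412.

\bibitem[CPZ]{cpz} D. Cristofaro-Gardiner, R. Prasad and B. Zhang,
\emph{Periodic Floer homology and the smooth closing lemma for area-preserving
surface diffeomorphisms}, arXiv:2110.02925.

\bibitem[EH]{eh} O. Edtmair and M. Hutchings, \emph{PFH spectral invariants and
$C^\infty$ closing lemmas}, arXiv:2110.02463.

\bibitem[E]{ekeland} I. Ekeland, \emph{On the variational principle}, J. Math.
Anal. Appl. {\bf 47} (1974), 324--353.

\bibitem[GS]{gs} S. Gan and Y. Shi, \emph{$C^r$-closing lemma for partially
hyperbolic diffeomorphisms with 1D-center bundle}, Math. Ann. (2022).

\bibitem[H]{herman} M. Herman, \emph{Exemples de flots hamiltoniens dont aucune
perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert
de surfaces d'\'energie}, C. R. Acad. Sci. Paris {\bf 312} (1991), 989--994.

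\bibitem[I]{irie} K. Irie, \emph{Strong closing lemmas in Hamiltonian dynamics},
arXiv:2512.05523.

\bibitem[KS]{ks} S. Kotani and B. Simon, \emph{Stochastic Schr\"odinger
operators and Jacobi matrices on the strip}, Commun. Math. Phys. {\bf 119}
(1988), 403--429.

\bibitem[M]{mane} R. Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math.
{\bf 116} (1982), 503--540.

\bibitem[P]{pugh} C. Pugh, \emph{The closing lemma}, Amer. J. Math. {\bf 89}
(1967), 956--1009.

\bibitem[PR]{pr} C. Pugh and C. Robinson, \emph{The $C^1$ closing lemma,
including Hamiltonians}, Ergod. Th. and Dynam. Sys. {\bf 3} (1983), 261--313.

\bibitem[S]{smale} S. Smale, \emph{Mathematical problems for the next century},
Math. Intelligencer {\bf 20}:2 (1998), 7--15.

\bibitem[W]{wegner} F. Wegner, \emph{Bounds on the density of states in
disordered systems}, Z. Phys. B {\bf 44} (1981), 9--15.

\bibitem[XZ]{xz} Z. Xia and H. Zhang, \emph{A $C^r$ closing lemma for a class of
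symplectic diffeomorphisms}, Nonlinearity {\bf 19} (2006), 511--516.

\end{thebibliography}
\end{document}
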